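# The Hamilton–Tian conjecture for log Fano pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normalized Kähler–Ricci flow on any klt log Fano pair converges to a Kähler–Ricci soliton, in the Gromov–Hausdorff sense and smoothly on the regular part of the limit. The limit is the canonical two-step degeneration of the pair and does not depend on the initial metric. No stability, symmetry or smoothability is assumed.

## 1. Introduction

A *log Fano pair* $(X,D)$ consists of a normal complex projective variety of dimension $n$ and an effective $\mathbb Q$-divisor such that $(X,D)$ is klt and $L=-(K_X+D)$ is ample. Put $X^\circ=X_{\rm reg}\setminus\operatorname{Supp}D$. We study the flow
$$\partial_t\omega_t=-\operatorname{Ric}\omega_t+\omega_t+2\pi[D],\qquad \omega_t\in2\pi c_1(L),$$
with bounded potentials that are smooth on $X^\circ$ for $t>0$. For $n=1$ this is the angle-preserving flow of Mazzeo–Rubinstein–Sesum [MRS], who studied it as a step towards a conical Hamilton–Tian conjecture.

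**Previous results.**

- For smooth $X$ and $D=0$, the Hamilton–Tian conjecture was proved by Tian–Zhang [TZ] for $n\le3$, and by Chen–Wang [CW] and Bamler [Ba] in general; see also [WZ]. The limit was identified in [CSW, DS, HL1]. These proofs start from Perelman's estimates.
- Phong–Song–Sturm–Wang [PSSW] settled the conical case $n=1$.
- For general pairs, weak convergence was known under assumptions that provide a canonical metric on $X$ itself: a proper Mabuchi functional [BBEGZ], or a soliton together with invariant initial data [BWN]. See [LZ] for the conical Kähler–Einstein case.
- Han–Li [HL1, HL2] and Blum–Liu–Xu–Zhuang [BLXZ] showed that every log Fano pair has a canonical two-step degeneration $(X_\infty,D_\infty)$ carrying a soliton $\omega_\infty$. This "algebraic Hamilton–Tian conjecture" makes no statement about the flow.

Recent work on klt varieties includes the RCD theorem of Guo–Song–Sturm [GSS], which assumes a Ricci lower bound, and the $L^1$ convergence of the inverse Monge–Ampère flow when a Kähler–Einstein metric exists [CDL]. To my knowledge, neither convergence of the Kähler–Ricci flow nor Perelman's bound on its Ricci potential was known for general singular Fano varieties.

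**Theorem A.** Let $\omega_t$ be any such flow on a log Fano pair $(X,D)$. There are embeddings of $X$ and $X_\infty$ in $\mathbb P^N$ by the $r$-th log anticanonical systems, and elements $g_t\in GL_{N+1}(\mathbb C)$, with the following properties for $t\ge 1$.

1. $g_t(X,D)\to(X_\infty,D_\infty)$ as $t\to\infty$. The potentials of $(g_t)_*\omega_t$ relative to $\omega_{FS}/r$ are uniformly bounded, and $(g_t)_*\omega_t\to\omega_\infty$ smoothly on compact subsets of $X_\infty^\circ$.
2. The metric completions of $(X^\circ,\omega_t)$ are compact and converge in the Gromov–Hausdorff sense to the completion of $(X_\infty^\circ,\omega_\infty)$.
3. The Ricci potential and the diameter are uniformly bounded. The Bergman density of $rL$ has a uniform positive lower bound (the partial $C^0$ estimate).
4. The $H$-functional decreases to $\inf H=-\inf\mathbf H^{\rm NA}$.

The proof of (2) uses a second new result, that the singular flow is a super Ricci flow.

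**Theorem B.** Let $P_{s,t}$, $0<s<t$, be the solution operator of $\partial_t-\Delta_{\omega_t}$ on bounded functions on $X^\circ$. For real $f\in C_c^\infty(X^\circ)$,
$$|\partial P_{s,t}f|^2_{\omega_t}\le e^{-(t-s)}P_{s,t}\big(|\partial f|^2_{\omega_s}\big).$$

The proofs use the algebraic results above, but neither Perelman's entropy nor Cheeger–Colding theory. A least action principle shows that every flow minimizes $H$ (§4). An almost minimizer is either close to the soliton or far from it (§§5–6). A connectedness argument in the initial data, in the spirit of [TZZZ], excludes the second possibility. We do not address whether the completion of $X_\infty^\circ$ is homeomorphic to $X_\infty$.

## 2. Conventions and quoted results

Metrics on $L$ are written additively. A metric $\phi$ has curvature $\omega_\phi=i\partial\bar\partial\phi$ and defines a measure $e^{-\phi}$ on $X$. For bounded plurisubharmonic (psh) $\phi$, put
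$$\mathrm{MA}(\phi)=\frac{\omega_\phi^n}{V},\qquad V=(2\pi)^nL^n,\qquad\mathcal L(\phi)=-\log\int e^{-\phi},\qquad\mu_\phi=e^{\mathcal L(\phi)-\phi}.$$
Call $\phi$ *admissible* if it is also smooth and Kähler on $X^\circ$ and its Ricci potential $\rho_\phi=\log(\mu_\phi/\mathrm{MA}(\phi))$ is bounded. Then set
$$H(\phi)=\int\rho_\phi\,d\mu_\phi .$$

A *flow* is a family of psh metrics, bounded locally uniformly in $t>0$ and smooth on $X^\circ\times(0,\infty)$, which solves
$$\dot\phi=\log\big(\mathrm{MA}(\phi)/e^{-\phi}\big).$$
Its *normalization* $\hat\phi_t=\phi_t-\int^t\mathcal L(\phi_s)\,ds$ satisfies $\partial_t\hat\phi=-\rho$. We write $\Delta=\operatorname{tr}_{\omega_t}i\partial\bar\partial$ and $\Box=\partial_t-\Delta$.

Given a Fubini–Study metric $\mathrm{FS}$ on $L$, let $\theta$ be its curvature and normalize it so that $\mu=e^{-\mathrm{FS}}$ has mass one. We write $\phi=\mathrm{FS}+u$ and $\mathrm{MA}(u)=\mathrm{MA}(\phi)$.

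**(Q1) Monge–Ampère equations** ([EGZ], [DGG, Thm. A], [BBEGZ, App. B]). Suppose $\int e^{-\alpha(u-\sup u)}d\mu\le A$ for all $\theta$-psh $u$. For a probability density $F\in L^2(\mu)$, the equation $\mathrm{MA}(u)=F\mu$ has a unique bounded solution with $\sup u=0$. Its size is bounded in terms of $n,\alpha,A,\|F\|_{L^2}$. It is smooth on $X^\circ$ if $-\log F$ is quasi-psh, smooth on $X^\circ$, and either bounded or with sufficiently small logarithmic poles.

**(Q2) Geodesics** ([Da], [Be2], [BBEGZ, App. C]). Two bounded psh metrics are joined by a geodesic $\gamma_t$, convex and uniformly Lipschitz in $t$. The Monge–Ampère energy $E$ is affine along it and $\mathcal L$ is convex. If $\mathcal L$ is affine, then $\gamma_t=\lambda(t)^*\gamma_0+ct$ for a homomorphism $\lambda:\mathbb C\to\operatorname{Aut}(X,D)$ such that $\lambda(i\mathbb R)$ preserves $\gamma_0$.

Let $\operatorname{env}(u,v)$ be the largest psh minorant of $u$ and $v$. Then $d_1(u,v)=E(u)+E(v)-2E(\operatorname{env}(u,v))$ is a distance. The Monge–Ampère measure of an envelope is carried by its contact set. If $u\le v$, then $\mathrm{MA}(u)\le\mathrm{MA}(v)$ on $\{u=v\}$.

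**(Q3) Existence of the flow** ([ST, BG, GLZ]). Each bounded psh metric that is continuous on $X^\circ$ is the initial value of a flow, bounded near $t=0$ and continuous on $X^\circ\times[0,\infty)$. On $X^\circ\times[a,T]$, $a>0$, it satisfies
$$\operatorname{tr}_{\omega_t}\theta\le C\operatorname{dist}_{\mathbb P^N}(\cdot,X\setminus X^\circ)^{-M}.\tag{2.1}$$
Here $C$ depends on the initial value but $M$ does not.

We recall why. On a log resolution with Kähler form $\tilde\omega$, write $\mu=e^{\psi^+-\psi^-}\tilde\omega^n$ and choose $\chi_0$ with logarithmic poles and $\theta+i\partial\bar\partial\chi_0\ge\tilde\omega$. The smooth approximating flows of [BG] satisfy
$$\Box(\log\operatorname{tr}_{\tilde\omega}\omega+\psi^-)\le B\operatorname{tr}_\omega\tilde\omega+1,$$
with $B$ independent of the initial value. Estimate (2.1) comes from the maximum principle for $(t-a/2)(\log\operatorname{tr}_{\tilde\omega}\omega+\psi^-)-(BT+1)(u-\chi_0)$.

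**(Q4) Filtrations** ([BLXZ, §§2–3]). Let $\mathcal F$ be a linearly bounded multiplicative filtration of $R=\bigoplus R_m$, $R_m=H^0(X,mrL)$, and let $I_{m,\lambda}$ be the base ideal of $\mathcal F^\lambda R_m$. Then
$$\mathbf H^{\rm NA}(\mathcal F)=\mathbf L^{\rm NA}(\mathcal F)+\log\int e^{-\lambda}\,\mathrm{DH}_{\mathcal F}(d\lambda),$$
where $\mathbf L^{\rm NA}$ equals the log canonical slope:
$$\mathbf L^{\rm NA}(\mathcal F)=\sup\{\lambda:\operatorname{lct}(X,D;I_{m,mr\lambda})>1/(mr)\text{ for some }m\}.\tag{2.2}$$
Two minimizers of $\mathbf H^{\rm NA}$ are equivalent after a translation. This means that, on a basis of $R_m$ compatible with both, their orders differ by $o(m)$ in mean absolute value.

**(Q5) Solitons** ([BWN, HL1, HL2, BLXZ]). A *soliton* on a log Fano pair $(Y,D_Y)$ is an admissible $\phi$ with $\rho_\phi=-\vartheta+\text{const}$, where $\vartheta=\partial_t|_{t=0}\lambda(t)^*\phi$ and $\lambda$ is as in (Q2). Automorphisms act on $L_Y$ canonically. Write $\lambda(t)=e^{t\eta/2}$ on sections, and let $\mathcal F_\eta$ be the filtration by the weights of $\eta$.

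Solitons are unique modulo automorphisms and constants. The group $\operatorname{Aut}(Y,D_Y,\eta)$ is reductive, the triple $(Y,D_Y,\eta)$ is K-polystable, and $\mathcal F_\eta$ minimizes $\mathbf H^{\rm NA}$, with $\mathbf L^{\rm NA}(\mathcal F_\eta)=0$.

The law of $\vartheta$ under $\mathrm{MA}(\phi)$ is $\mathrm{DH}_{\mathcal F_\eta}$, and $\int\vartheta\,d\mu_\phi=0$ since $\mathcal L$ is invariant. These two facts also hold for invariant Fubini–Study metrics on any log Fano pair with such a $\lambda$. For a soliton they give $H(\phi)=-\mathbf H^{\rm NA}(\mathcal F_\eta)$.

**(Q6) The two-step degeneration** ([BLXZ, Thms. 1.1–1.3], [HL1]). The pair $(X,D)$ has a finitely generated minimizer $\mathcal F$ of $\mathbf H^{\rm NA}$ with $\mathbf L^{\rm NA}(\mathcal F)=0$. Its associated graded ring defines a K-semistable log Fano triple $(X_0,D_0,\xi)$. This triple has a unique K-polystable equivariant special degeneration $(X_\infty,D_\infty,\xi)$, which carries a soliton $\phi_\infty$. Put
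$$h=H(\phi_\infty)=-\mathbf H^{\rm NA}(\mathcal F).$$

Fix $r$ sufficiently divisible and let $G=GL_{N+1}(\mathbb C)$. The three pairs define points $z,z_0,z_\infty$ in the product of a Hilbert scheme and a Chow variety, which we embed equivariantly in a projective space $\mathbb P(\mathbb V)$. We can arrange that $\xi$ is real diagonal and
$$z_0=\lim_{t\to\infty}e^{t\xi/2}z,\qquad z_\infty\in\overline{G_\xi z_0},$$
where $G_\xi$ is the centralizer of $\xi$.

## 3. Uniform estimates near a klt degeneration

Let $Z=\overline{Gz}$. A point $y\in Z$ represents a pair $(Y,D_Y)$. Let $Z^\circ$ be the set where $Y$ is normal and embedded by a complete linear system and $(Y,D_Y)$ is klt.

Over the locus of normal fibres in a resolution $S\to Z$ we have a normal family $(\mathcal X,\mathcal D)$, and $\mathcal D$ contains no fibre. The divisor $r(K_{\mathcal X/S}+\mathcal D)+\mathcal O(1)$ is trivial on the generic fibre. As all fibres are integral, it is pulled back from $S$. By inversion of adjunction $Z^\circ$ is open, and $\mathcal O_Y(1)\simeq rL_Y$ for $y\in Z^\circ$.

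We thus get normalized metrics $\mathrm{FS}_y$ with curvature $\theta=\omega_{FS}/r$, and measures $\mu_y$. Define
$$\beta_y=\frac1{2r(n+1)}\log\frac{\mathrm{MA}(\mathrm{FS}_y)}{\mu_y}.$$
Since $\operatorname{Ric}(\theta|_Y)\le r(n+1)\theta$, we have $\theta+i\partial\bar\partial\beta_y\ge\theta/2$ on $Y^\circ$.

If $y_j\to y$ in $Z^\circ$, then $Y_j$ is a graph over each compact subset of $Y^\circ$ for large $j$. Local convergence is understood through these graphs. We abbreviate $\mu_{y_j}$ to $\mu_j$, and so on.

**Lemma 3.1.** Let $y_j\to y$ in $Z^\circ$. Then $\mu_j\to\mu_y$ locally smoothly on $Y^\circ$, $\beta_j\le C$, and $\beta_j(x_j)\to-\infty$ whenever $x_j\to x\in Y\setminus Y^\circ$. Moreover, with constants $\alpha,C>0$ uniform near $y$,
$$\int e^{-\alpha\beta_j}d\mu_j\le C,\qquad\int e^{-\alpha(u-\sup u)}d\mu_j\le C\quad\text{for all $\theta$-psh $u$ on }Y_j.$$

*Proof.* Let $\pi:Y\to\mathbb P^n$ be a finite linear projection. The $r$-th power of its Jacobian is a holomorphic section $J$ of $\mathcal O(r(n+1)-1)$ on $\mathcal X$, locally over $S$. Its divisor on a fibre is $r(\operatorname{Ram}\pi+D_Y)$, which contains the singular locus by purity.

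A local trivialization over $S$ gives unnormalized measures $\tilde\mu_s$, uniformly comparable to $|J|^{-2/r}\pi^*dV$. For finitely many general projections, $\theta^n/\tilde\mu_s$ is comparable to $\sum|J_a|^{2/r}$. This sum vanishes exactly on $Y\setminus Y^\circ$.

We claim that, for small $\varepsilon>0$,
$$\int_{\mathcal X_s}|J|^{-2\varepsilon}d\tilde\mu_s\le C\quad\text{locally on }S.\tag{3.1}$$
Choose $\varepsilon$ so that $\mathcal D'=\mathcal D+\varepsilon\operatorname{div}J$ has klt fibres. By [ALT], after an alteration of $S$ there is a semistable modification of $\mathcal X$ whose boundary contains the preimage of $\mathcal D'$ and the exceptional divisors. Locally it has the form $t_i=\prod_{k\in I_i}x_k$ with disjoint sets $I_i$.

The measure in (3.1) is at most a constant times $\prod|x_k|^{2a_k}$ times the relative logarithmic volume form. Here $a_k$ is the log discrepancy of $\{x_k=0\}$ for $\mathcal D'+\sum\{t_i=0\}$. Horizontal divisors have $a_k>0$. Over the generic point of $\{t_i=0\}$ the pair is plt, by inversion of adjunction. So $a_k>0$ for all $k\in I_i$ except at most one, for which $a_k=0$.

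Eliminate one variable from each $I_i$, choosing that exceptional variable if it occurs. The integral is then bounded by a product of finite integrals $\int_{|x|<1}|x|^{2a_k-2}$. This proves (3.1) for general $s$, and Fatou's lemma gives it for all $s$.

By (3.1) the total masses of $\tilde\mu_s$ are continuous. All assertions except the last follow.

Now let $u_j$ be $\theta$-psh on $Y_j$ with $\sup u_j=u_j(x_j)=0$ and $x_j\to x$. Choose a linear space $\Lambda$ of codimension $n-1$ through $x$ that meets $Y\setminus Y^\circ$ in a finite set. Choose a small ball $B$ about $x$ whose boundary misses this set, and linear spaces $\Lambda_j\to\Lambda$ through $x_j$.

The maximum principle on $Y_j\cap\Lambda_j\cap B$ gives points of $\partial B$ where $u_j\ge-C$, and these accumulate in $Y^\circ$. As $Y^\circ$ is connected, $u_j$ is bounded in $L^1_{\rm loc}(Y^\circ)$.

The traces $\pi_*u_j$ are therefore $L^1$-bounded and, up to uniformly bounded terms, psh with respect to a fixed form on $\mathbb P^n$. Also $u_j\ge(\pi_*u_j)\circ\pi$. Skoda's estimate on $\mathbb P^n$ gives $\int e^{-\alpha'u_j}\pi^*dV\le C$. Hölder's inequality and (3.1) finish the proof. ∎

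Thus (Q1) holds uniformly near $y$, and no $\mu_j$-mass escapes to $Y\setminus Y^\circ$. Let $\psi^\circ$ solve $\mathrm{MA}(\psi^\circ)=\mu$, and put
$$\mathcal P(u)=\dot u-\log(\mathrm{MA}(u)/\mu)-u.$$

**Lemma 3.2 (comparison).** Let $u,v$ be bounded $\theta$-psh families, continuous on $X^\circ\times[0,T]$ and smooth for $t>0$. If $\mathcal P(v)\le A_1$ and $\mathcal P(u)\ge-A_2$, then
$$v_t-u_t\le e^t\sup(v_0-u_0)+(A_1+A_2)(e^t-1).$$

*Proof.* The function $\chi=\psi^\circ/2+\beta$ has $\mathrm{MA}(\chi)\ge2^{-n}\mu$. By concavity of $\log\det$,
$$v^\varepsilon=(1-\varepsilon e^t)v+\varepsilon e^t\chi\tag{3.2}$$
satisfies $\mathcal P(v^\varepsilon)\le A_1+C\varepsilon$. It tends to $-\infty$ at $X\setminus X^\circ$. Apply the classical maximum principle and let $\varepsilon\to0$. ∎

In particular, flows are unique and depend continuously on their initial values in the sup norm. If $\phi_0$ is admissible, then $|\phi_t-\phi_0|\le Ct$ for $t\le1$.

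**Lemma 3.3.** Let $y_j=g_jz\to y\in Z^\circ$, and let $\mathrm{FS}_j+u^j$ be flows with $|u^j|\le C$ on $[a,T]$, $a>0$. Then $\dot u^j$ is uniformly bounded on compact subintervals of $(a,T)$. A subsequence converges locally smoothly on $Y^\circ\times(a,T)$ to a flow on $Y$.

*Proof.* We use a scaling argument from [GLZ]. Shift time so that $a=0$. For small $\varepsilon$ put $\ell=1\pm\varepsilon$ and define $b$ by $1-b=(1-2\varepsilon)\ell$, so that $\varepsilon\le b\le3\varepsilon$. Let
$$v_t=(1-2\varepsilon)u_{\ell t}+2\varepsilon\psi^\circ,\qquad F=\mathrm{MA}(u_{\ell t})/\mu.$$
The inequalities of Minkowski and Jensen give
$$\log\frac{\mathrm{MA}(v)}\mu\ge n\log\big((1-2\varepsilon)F^{1/n}+2\varepsilon\big)\ge(1-b)\log F-C\varepsilon.$$
Hence $\mathcal P(v)\le C\varepsilon$, and Lemma 3.2 gives $u_{\ell t}\le u_t+C\varepsilon$. Using both signs, $|t\dot u|\le C$.

On a smaller interval $[a',T']$ consider
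$$Q=(t-a')\log\operatorname{tr}_\omega\theta-A(u^j-\beta_j).$$
Each $Y_j$ is a copy of $X$. Changing the embedding changes $\beta$ and $\log\operatorname{tr}_\omega\theta$ by bounded functions. So by (2.1), $Q\to-\infty$ at $Y_j\setminus Y_j^\circ$ for some $A$ independent of $j$.

The Chern–Lu inequality gives $\Box\log\operatorname{tr}_\omega\theta\le K\operatorname{tr}_\omega\theta$ with $K$ determined by $(\mathbb P^N,\theta)$. Also $\Box(u^j-\beta_j)\ge\frac12\operatorname{tr}_\omega\theta-C$. After increasing $A$, the maximum principle gives $Q\le C$ uniformly in $j$.

With the bound on $\dot u^j$, the metrics are uniformly equivalent to $\theta$ on compact sets. The interior estimates for the Kähler–Ricci flow [SW] give the conclusion. ∎

## 4. The $H$-functional

Lemma 4.1 and parts (a), (b) of Proposition 4.2 hold on any log Fano pair. The first inequality below is a singular version of Lempert's principle of least action [Le]. For related geodesic arguments on smooth Fano manifolds, see [Hi].

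**Lemma 4.1.** Let $(\phi_t)_{0\le t\le T}$ be a path of bounded psh metrics, Lipschitz in the sup norm and piecewise smooth on $X^\circ$, with $\psi=\phi_0$ admissible. Let $\gamma$ be the geodesic on $[0,T]$ with the same endpoints. Put
$$\mathcal A=\frac1T\int_0^T\!\!\int e^{-\dot\phi_t}\mathrm{MA}(\phi_t)\,dt,\qquad I=\int e^{-\dot\gamma_0}\mathrm{MA}(\psi),\qquad\nu=I^{-1}e^{-\dot\gamma_0}\mathrm{MA}(\psi).$$
Then $I\le\mathcal A$ and
$$0\le\operatorname{Ent}(\mu_\psi|\nu)\le H(\psi)+\frac{\mathcal L(\phi_T)-\mathcal L(\psi)}T+\log\mathcal A.\tag{4.1}$$

*Proof.* The quantity
$$\delta(u,v)=E(u)-E(\operatorname{env}(u,v))=\tfrac12\big(d_1(u,v)+E(u)-E(v)\big)$$
satisfies the triangle inequality. Concavity of $E$ and the contact set properties give $\delta(u,v)\le\int(u-v)_+\mathrm{MA}(v)$. By Scheffé's lemma, $\mathrm{MA}(\phi_t)$ is continuous in total variation. Subdividing $[0,T]$, we obtain
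$$\delta(\psi,\phi_T)\le\int_0^T\!\!\int(-\dot\phi_t)_+\mathrm{MA}(\phi_t)\,dt.$$

Let $\sigma$ be the geodesic from $\psi$ to $\operatorname{env}(\psi,\phi_T)$. Then $\dot\sigma_0\le\min(0,\dot\gamma_0)$. Since $E$ is affine along $\sigma$ and $E(\sigma_t)-E(\psi)\le\int(\sigma_t-\psi)\mathrm{MA}(\psi)$,
$$T\int(-\dot\gamma_0)_+\mathrm{MA}(\psi)\le\delta(\psi,\phi_T).$$

Apply both inequalities to $\phi_t-ct$ and integrate in $c$, using $e^{-x}=\int_{\mathbb R}e^{-c}(c-x)_+dc$. This gives $I\le\mathcal A$. Finally,
$$\operatorname{Ent}(\mu_\psi|\nu)=H(\psi)+\int\dot\gamma_0\,d\mu_\psi+\log I.$$
The middle term is the initial slope of the convex function $\mathcal L(\gamma_t)$, so (4.1) follows. ∎

**Proposition 4.2.**

(a) Along any flow, $H$ is nonincreasing, including from $t=0$ if $\phi_0$ is admissible. Its limit is the infimum of $H$ over admissible metrics.

(b) If $H$ is constant along a flow, then $\phi_t=\lambda(t)^*\phi+c(t)$ for a soliton $\phi$, with $c$ continuous on $[0,\infty)$.

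(c) There is $C_1$ such that every admissible $\psi$ on $(X,D)$ satisfies $H(\psi)\ge h$ and
$$\int\big(\mathrm{MA}(\psi)-C_1\mu_\psi\big)_+\le C_1\sqrt{H(\psi)-h}.\tag{4.2}$$

*Proof.* (a) A normalized flow has $\mathcal A=1$, and $l(t)=\mathcal L(\hat\phi_t)$ has $l'=-H$. So (4.1) gives $l(T)\ge l(a)+(T-a)l'(a)$ for $0<a<T$. This says that $(l(T)-l(a))/(T-a)$ is nondecreasing in $a$. Hence $l$ is convex and $H$ is nonincreasing.

If $\phi_0$ is admissible, replace the flow on $[0,a]$ by the affine segment and let $a\to0$. Then (4.1) gives $H(\phi_T)\le T^{-1}\int_0^TH\le H(\phi_0)$.

For any admissible $\psi$, follow the affine segment from $\psi$ to $\hat\phi_1$ and then the normalized flow. As $T\to\infty$ we have $\mathcal A\to1$, so (4.1) gives $\lim H(\phi_t)\le H(\psi)$.

(b) On any interval $[a,T]$ the right side of (4.1) vanishes. Hence $\mathcal L$ is affine along $\gamma$, and $\nu=\mu_{\phi_a}$, that is, $\rho_{\phi_a}=-\dot\gamma_0+\text{const}$. By (Q2), $\phi_a$ is a soliton. By uniqueness the flow is self-similar for $t\ge a$. Let $a\to0$ and note that $c$ solves a linear ODE with constant coefficients.

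(c) Let $\chi_t=r^{-1}\log\sum e^{t\xi_i}|Z_i|^2$, restricted to $X$. This is the pullback of the Fubini–Study metric by $e^{t\xi/2}$. Its velocity is the pullback of the bounded function
$$\vartheta=r^{-1}\sum\xi_i|Z_i|^2\Big/\sum|Z_i|^2.$$
Since $e^{t\xi/2}z\to z_0\in Z^\circ$, Lemma 3.1 and (Q5) give
$$\frac d{dt}\mathcal L(\chi_t)\to\int_{X_0}\vartheta\,d\mu_{z_0}=0,\qquad\int e^{-\dot\chi_t}\mathrm{MA}(\chi_t)\to e^{-h}.$$

Follow the affine segment from $\psi$ to $\chi_1$ and then $\chi_t$ up to time $T$. As $T\to\infty$, (4.1) gives
$$0\le\operatorname{Ent}(\mu_\psi|\nu)\le H(\psi)-h+o(1).$$
Also $|\dot\gamma_0|\le T^{-1}\sup|\chi_T-\psi|\le\sup|\vartheta|+o(1)$. So for large $T$ we have $\mathrm{MA}(\psi)\le C_1\nu$, with $C_1$ independent of $\psi$. Pinsker's inequality gives (4.2). ∎

Inequality (4.2) will take the place of Perelman's estimate.

## 5. The limit is isolated

**Lemma 5.1.** Let $y_j\to y$ in $Z^\circ$, where $y$ carries a soliton with generator $\eta$ and $H=h$. Let $\mathcal F_j$ be linearly bounded filtrations on the section rings of $y_j$. Assume they have the same jumping numbers, with multiplicity, in each degree, and that $\mathbf L^{\rm NA}(\mathcal F_j)=0$ and $\mathbf H^{\rm NA}(\mathcal F_j)=-h$. Then every subsequential limit $\mathcal F'$ satisfies $\mathcal F'^\lambda R_m\subset\mathcal F_\eta^\lambda R_m$.

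*Proof.* The spaces $R_m$ form vector bundles over $Z^\circ$ by Kawamata–Viehweg vanishing, and limits are taken in their flag bundles. The limit $\mathcal F'$ is multiplicative and has the same jumping numbers.

Log canonical thresholds are lower semicontinuous in families, so (2.2) gives $\mathbf L^{\rm NA}(\mathcal F')\le0$. Thus $\mathbf H^{\rm NA}(\mathcal F')\le-h=\mathbf H^{\rm NA}(\mathcal F_\eta)$. By (Q4) and (Q5), $\mathcal F'$ is equivalent to a translate of $\mathcal F_\eta$. The translation is zero, since both have $\int e^{-\lambda}\mathrm{DH}=e^{-h}$.

Suppose some nonzero $s\in R_m$ has $\operatorname{ord}_{\mathcal F'}s>\operatorname{ord}_\eta s$. Since $R$ is a domain, $\operatorname{ord}_\eta$ is additive on products. So for small $\varepsilon,c>0$ and large $k$, every nonzero element of $s^kR_{\lfloor\varepsilon k\rfloor}$ has $\operatorname{ord}_{\mathcal F'}-\operatorname{ord}_\eta\ge ck$.

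Take a basis of $R_{km+\lfloor\varepsilon k\rfloor}$ compatible with both filtrations. The span of the basis vectors for which the difference is less than $ck$ meets $s^kR_{\lfloor\varepsilon k\rfloor}$ trivially. So a fixed positive proportion of the basis has difference at least $ck$. This contradicts equivalence. ∎

**Proposition 5.2.** There is a neighbourhood $U$ of $z_\infty$ in $Z^\circ$ such that every $y\in U$ carrying a soliton with $H=h$ lies in $Gz_\infty$.

*Proof. Step 1: solitons in $Z^\circ$ have only finitely many systems of weights.* Conjugate the generator $\eta$ into the diagonal torus. Let $T'$ be the identity component of the stabilizer of $y$ in that torus. There are finitely many possible $T'$, and each fixed locus $(Z^\circ)^{T'}$ has finitely many components.

On a component, the $T'$-modules $R_m$ are constant. So is the character comparing the action on $\mathcal O(1)$ with the canonical one, since it is integral and continuous in $y$. By (Q5), $\eta$ is the minimizer of the strictly convex function $\eta'\mapsto\int e^{-\lambda}\mathrm{DH}_{\mathcal F_{\eta'}}$ on canonical lifts. Hence the component determines $\eta$ and all its weights.

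*Step 2: convergence of flags.* Suppose $y_i\to z_\infty$ are counterexamples, with generators $\eta_i$. For $x\in Z$, let $w(x,\eta)$ be the largest $\eta$-weight occurring in a vector of $\mathbb V$ representing $x$. It depends only on $x$ and the weighted flag that $\eta$ defines on linear forms, and it is lower semicontinuous in this pair.

By Step 1 we may assume that the jumping numbers of $\mathcal F_{\eta_i}$ and the numbers $w(y_i,\eta_i)$ are independent of $i$. Fix one $(y,\eta)=(y_i,\eta_i)$ and choose $g_jz\to y$.

Apply Lemma 5.1 to $(g_jz,g_j\mathcal F)\to y$ and to $(y_i,\mathcal F_{\eta_i})\to z_\infty$. For all $\lambda$ we get
$$\dim\mathcal F^\lambda R_1\le\dim\mathcal F_\eta^\lambda R_1\le\dim\mathcal F_\xi^\lambda R_1=\dim\mathcal F^\lambda R_1.$$
So equality holds. After passing to subsequences, the weighted flags on linear forms converge to those of $\eta$ and $\xi$ respectively. Semicontinuity now gives
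$$w(z_\infty,\xi)\le w(y,\eta)\le w(z,\xi)=w(z_0,\xi)=w(z_\infty,\xi).\tag{5.1}$$

*Step 3: conclusion.* Move $y$ by $G$ so that $\eta=\xi$. Modify $g_j$ by elements tending to the identity so that $g_j$ preserves the flag of $\xi$. Let $\bar g_j\in G_\xi$ be its Levi part.

The top weight component of $g_jz$ is $\bar g_jz_0$. By (5.1), $y$ is an eigenvector of that same weight, so $\bar g_jz_0\to y$.

The stabilizer of $y$ in $G_\xi$ is reductive by (Q5). Luna's slice theorem and the Hilbert–Mumford criterion give a one-parameter subgroup of $G_\xi$ degenerating a point of $G_\xi z_0$ to $y$; see [Do, CSW]. Thus $y$ is a K-polystable equivariant special degeneration of $(X_0,D_0,\xi)$. By (Q6), $y\in Gz_\infty$, a contradiction. ∎

## 6. Convergence of the flow

For $g\in G$ and a bounded metric $\psi$ on $L$, identify $X$ with $gX$ and put
$$\mathcal N_g(\psi)=\int\Big(\frac{d\mu_\psi}{d\mu_{gz}}\Big)^2d\mu_{gz}\ge1.$$
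Let $\mathcal N_\infty$ be the same quantity for $\phi_\infty$ on $z_\infty$. Choose $\delta>0$ so that the closed $3\delta$-ball about $z_\infty$ in $Z$ lies in $U$. Define
$$\mathfrak d(\psi)=\inf_{g\in G}\max\Big\{\frac{\operatorname{dist}(gz,z_\infty)}\delta,\ \frac{\mathcal N_g(\psi)}{2\mathcal N_\infty}\Big\}.$$
The function $\log\mathfrak d$ is Lipschitz in the sup norm.

**Lemma 6.1.** There are admissible $\psi_j$ with $H(\psi_j)\to h$ and $\limsup\mathfrak d(\psi_j)\le1/2$.

*Proof.* Write $\mathrm{MA}(\phi_\infty)=e^F\mu_{z_\infty}$ and take $y_j=g_jz\to z_\infty$. Choose uniformly bounded $F_j\in C_c^\infty(Y_j^\circ)$ converging locally uniformly to $F$. Solve $\mathrm{MA}(u_j)=c_je^{F_j}\mu_j$.

Then $c_j\to1$ and the $u_j$ are uniformly bounded. A subsequence converges in $L^1_{\rm loc}$ to a bounded $\theta$-psh function $u$ on $X_\infty$.

Lower bounds for Monge–Ampère measures by continuous densities pass to such limits: convolve in charts and use concavity of $\det^{1/n}$. So $\mathrm{MA}(u)\ge e^F\mu_{z_\infty}$. The masses agree, so equality holds and $\mathrm{FS}+u=\phi_\infty+\text{const}$.

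For $\psi_j=\mathrm{FS}_j+u_j$, bounded convergence gives $H(\psi_j)\to h$ and $\mathcal N_{g_j}(\psi_j)\to\mathcal N_\infty$. ∎

Together with Proposition 4.2, this proves Theorem A(4).

**Proposition 6.2.** Let $\psi_j$ be admissible, with $H(\psi_j)\to h$ and $\mathfrak d(\psi_j)\le2$. After passing to a subsequence and adding constants, there are $g_j$ with $g_jz\to y\in Gz_\infty$ such that the flows $\mathrm{FS}_j+u^j_t$ starting from $\psi_j$ satisfy:

1. $u^j$ and $\dot u^j$ are uniformly bounded on compact subintervals of $(0,\infty)$;
2. $u^j$ converges locally smoothly on $Y^\circ\times(0,\infty)$ to a soliton flow $u^\infty$;
3. $u_0^j\to u_0^\infty$ in $L^1_{\rm loc}(Y^\circ)$, and $\sup_j\int e^{-pu_0^j}d\mu_j<\infty$ for every $p>0$.

*Proof.* Choose $g_j$ with $g_jz\to y\in U$ and $\mathcal N_{g_j}(\psi_j)\le C$. Normalize $\sup u_0^j=0$. We drop the index $j$.

*Step 1: integrability.* We use an envelope argument as in [GL]. By (4.2),
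$$\mathrm{MA}(u_0)\le F\mu+\nu',\qquad\|F\|_{L^2(\mu)}\le C,$$
where $\nu'$ has bounded density and mass $a^n$, with $a=a_j\to0$. Choose a bounded $\theta$-psh $w$ with $a^n\mathrm{MA}(w)=\nu'$ and $\sup w=0$.

Let $v$ be the largest $\theta$-psh minorant of $(u_0-aw)/(1-a)$. On the contact set,
$$(1-a)^n\mathrm{MA}(v)+a^n\mathrm{MA}(w)\le\mathrm{MA}(u_0).$$
Hence $(1-a)^n\mathrm{MA}(v)\le F\mu$ everywhere, and $\operatorname{osc}v\le C$ by (Q1).

The contact set carries $\mathrm{MA}(v)$, so its $\mu$-measure is bounded below by Cauchy–Schwarz. It therefore contains a point where $u_0\ge-C$. Thus $v\ge-C$ and
$$u_0\ge aw-C.$$
Since $a\to0$, Lemma 3.1 bounds $\int e^{-pu_0}d\mu$ for each $p$.

*Step 2: smoothing.* We use a subsolution as in [GZ]. Fix $\tau\in(0,1]$ and solve $\mathrm{MA}(\psi)=ce^{-(1+1/\tau)u_0}\mu$. By Step 1, $|\psi|+|\log c|\le C_\tau$. For $0\le t\le\tau$ put
$$v_t=(1-t/\tau)u_0+(t/\tau)\psi+n(t\log t-t).$$
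From $\mathrm{MA}(v_t)\ge(t/\tau)^n\mathrm{MA}(\psi)$ and $u_0\le0$ we get $\mathcal P(v)\le C_\tau$. Hence $u_t\ge v_t-C_\tau t$.

In particular $u_\tau\ge-C_\tau$, and comparison with $\psi^\circ$ gives lower bounds at later times. The case $\tau=1$ gives $u_t\ge u_0-c(t)$, where $c(t)\to0$ as $t\to0$, uniformly in $j$.

Jensen's inequality gives $\frac d{dt}\int u_t\,d\mu\le\int u_t\,d\mu$. Therefore $\int u_t\,d\mu\le\int u_0\,d\mu\le0$. It follows that $\sup u_t\le C$ and
$$\|u_t-u_0\|_{L^1(\mu)}\le2c(t).\tag{6.1}$$

*Step 3: the limit.* Lemma 3.3 gives (1) and a limit flow on $Y$. Since $h\le H(\phi^j_t)\le H(\psi_j)\to h$, bounded convergence shows that the limit has $H\equiv h$. It is a soliton flow by Proposition 4.2(b), and $y\in Gz_\infty$ by Proposition 5.2. Finally, (6.1) gives the convergence in (3). ∎

By uniqueness of solitons, we may multiply all $g_j$ by one fixed element of $G$ so that $y=z_\infty$ and the limit at any one prescribed time is $\phi_\infty$ plus a constant. Properties (1)–(3) are preserved. Prescribing time $0$, property (3) gives $\mathcal N_{g_j}(\psi_j)\to\mathcal N_\infty$, so $\limsup\mathfrak d(\psi_j)\le1/2$. This proves the following.

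**Corollary 6.3 (gap).** There is $\varepsilon_0>0$ such that no admissible $\psi$ has both $H(\psi)\le h+\varepsilon_0$ and $1\le\mathfrak d(\psi)\le2$.

**Proof of Theorem A(1).** Let $\phi_t$ be the given flow. By Lemma 6.1, choose an admissible $\psi$ with $H(\psi)<h+\varepsilon_0$ and $\mathfrak d(\psi)<1$. For $s\in[0,1]$ let $\phi^s_t$ be the flow starting from $(1-s)\psi+s\phi_1$.

The functions
$$s\mapsto\int_{T-1}^TH(\phi^s_t)\,dt=\mathcal L(\phi^s_{T-1})-\mathcal L(\phi^s_T)+\int_{T-1}^T\mathcal L(\phi^s_t)\,dt$$
are continuous and decrease to $h$ as $T\to\infty$. By Dini's theorem there is $T$ such that $H(\phi^s_t)<h+\varepsilon_0$ on the connected set
$$\big(\{0\}\times[0,\infty)\big)\cup\big([0,1]\times[T,\infty)\big).$$
On this set $\mathfrak d(\phi_t^s)$ is continuous, avoids $[1,2]$, and is less than $1$ at $(0,0)$. Hence $\mathfrak d(\phi_t)<1$ for all $t\ge T+1$.

Given $t_j\to\infty$, apply Proposition 6.2 to $\phi_{t_j-2}$ and prescribe time $2$. We obtain, along a subsequence:

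**(∗)** There are $g_jz\to z_\infty$ such that the flows $\phi_{t_j-1+t}$, $0\le t\le1$, have $u^j$ and $\dot u^j$ uniformly bounded after adjusting constants. They converge locally smoothly to the soliton flow $\lambda(t-1)^*\omega_\infty$.

The $L^2(\mu_j)$ norms of $\mathrm{MA}(\phi_{t_j})/\mu_j$ converge to that of the soliton. So (Q1) bounds $\operatorname{osc}u_1^j$, for large $j$, by a constant independent of the sequence. Since every sequence $t_j\to\infty$ has such a subsequence, (1) follows. ∎

Statement (∗) also bounds the Ricci potential. At each point, some homogeneous coordinate of $g_tX$ has pointwise norm bounded below and $L^2$ norm bounded above, because the potentials are bounded. This is the partial $C^0$ estimate. The diameter bound is proved in §8.

## 7. Proof of Theorem B

Shift time so that the interval is $[0,T]$, with $u$ and $\dot u$ bounded. For a suitable constant $C$, the function $b_t=\beta-u_t-C$ satisfies
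$$b\le0,\qquad\Delta b\ge-n,\qquad\Box b\le C,\tag{7.1}$$
and tends to $-\infty$ at $X\setminus X^\circ$. So the maximum principle holds for bounded solutions of the heat equation on $X^\circ$. Such solutions exist by exhaustion. Thus $P_{s,t}$ is well defined and positive, and $P_{s,t}1=1$.

We use Berman's quantization of the flow [Bm]. Let $k\to\infty$ through factorials. For a metric $\Phi$ on $L|_{X^\circ}$ put
$$B_k\Phi=\frac1k\log\Big(\frac1{h^0(kL)}\sup\Big\{|S|^2:S\in H^0(X,kL),\ \int|S|^2e^{-(k+1)\Phi}\le1\Big\}\Big).$$
This operator has three standard properties.

(i) It is monotone, and $B_k(\Phi+c)=B_k\Phi+(1+1/k)c$.

(ii) It preserves bounded families that are jointly psh on $X$ times a disc. This is positivity of Bergman kernels [Be1, BP], applied on an affine open subset of $X^\circ$. The $L^2$ sections there extend to $X$ because $X$ is normal and $D$ is effective.

(iii) For $\Phi$ in a bounded subset of $C^\infty_{\rm loc}(X^\circ)$, locally uniformly,
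$$e^{k(B_k\Phi-\Phi)}e^{-\Phi}\le V^{-1}(\omega_\Phi)_+^n+o(1).$$
Here $(\omega_\Phi)_+^n$ is $\omega_\Phi^n$ where $\omega_\Phi\ge0$, and zero elsewhere. Equality holds up to $o(1)$ if the $\Phi$ are also psh on $X$ and locally uniformly strictly psh on $X^\circ$. The upper bound is the local submean inequality. The lower bound is the usual peak section construction, using Hörmander's estimate on $X^\circ$, which carries a complete Kähler metric.

Let $\Phi_0$ be a bounded psh metric and $\Phi_m=B_k^m\Phi_0=\mathrm{FS}+U_m$.

**Step 1: a priori bounds.** We show that for every $\varepsilon>0$, large $k$ and $m\le kT$,
$$\varepsilon\beta-C_\varepsilon\le U_m\le C.\tag{7.2}$$

We have $\int e^{k(U_{m+1}-U_m)-U_m}d\mu=1$. Jensen's inequality gives $\int U_{m+1}d\mu\le(1+1/k)\int U_md\mu$, and the upper bound follows.

For the lower bound, take a log resolution $\tilde X$ that is an isomorphism over $X^\circ$. Choose an effective divisor $\Xi$ over $X\setminus X^\circ$ such that $A=L-\varepsilon'\Xi$ is ample for small rational $\varepsilon'>0$. For small $\varepsilon'$ the measure $|s_\Xi|^{-2\varepsilon'}\mu$ is still klt.

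Kawamata's covering lemma gives a smooth finite Galois cover $q:W\to\tilde X$ on which this measure pulls back to a bounded density. Let $\Gamma$ be its group and $d=|\Gamma|$. A smooth positive $\Gamma$-invariant metric on $q^*A$ descends to a continuous metric $\phi_A$. Put $\Psi=\phi_A+\varepsilon'\log|s_\Xi|^2$, a metric on $L$.

For each $x\in W$ there is a peak section $s_x$ of $(k/d)q^*A$ with
$$|s_x(x)|=1,\qquad\sup|s_x|\le C,\qquad\int_W|s_x|^2\le Ck^{-n}.$$
Let $s=\sum_{\gamma\in\Gamma}c_\gamma s_{\gamma x}$, with $c_\gamma$ independent and uniform in the unit disc. At each point of $\Gamma x$, the probability that $|s|^2<1/(2d)$ is at most $1/(2d)$. So some choice has $|s|^2\ge1/(2d)$ on all of $\Gamma x$.

The product $\prod_\gamma\gamma^*s$ descends to $\tilde X$. Multiplying by $s_\Xi^{k\varepsilon'}$ gives $S\in H^0(X,kL)$ with
$$|S|^2e^{-k\Psi}(q(x))\ge c,\qquad\int|S|^2e^{-(k+1)\Psi}\le Ck^{-n}.$$
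Thus $B_k\Psi\ge\Psi-C/k$. By (i), $\Phi_m\ge\Psi-C$ for $m\le kT$. Taking $\varepsilon'$ small proves (7.2).

**Step 2: comparison with the flow.** Let $m=\lfloor kt\rfloor$. We claim that, on $X^\circ$:

(a) if $\Phi_0=\phi_0$, then $\liminf_k\Phi_m\ge\phi_t$;

(b) if $\Phi_0=\phi_0+F$ with $F$ smooth and bounded, then $\limsup_k\Phi_m\le\phi_t+e^tP_{0,t}F$.

For (a), let $v$ be the perturbation (3.2) of $u$, minus $C\varepsilon e^t$. Choose $C$ so that $\mathcal P(v)\le0$ and $v_0\le u_0$. By (7.2), used with $\varepsilon/2$, we have $U_m\ge v_{m/k}$ outside a compact set $K\subset X^\circ$ independent of $k$ and $m$. On $K$, (iii) gives
$$B_k(\mathrm{FS}+v_{m/k})\ge\mathrm{FS}+v_{(m+1)/k}-o(1/k).$$
By (i) and induction, $U_m\ge v_{m/k}-e_m$, where $e_0=0$ and $e_{m+1}=(1+1/k)e_m+o(1/k)$. So $e_m\to0$. Let $\varepsilon\to0$.

For (b), put $F_t^\varepsilon=P_{0,t}F+\varepsilon(Ct-b_t)$, so that $\Box F^\varepsilon\ge0$, and let $\Psi_t=\phi_t+e^tF^\varepsilon_t$. By (7.2), $\Phi_m\le\Psi_{m/k}$ outside a fixed compact set. On that set we use (iii) and the elementary inequality
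$$(\omega_{\Psi_t})_+^n\le\exp(e^t\Delta F_t^\varepsilon)\,\omega_t^n.$$
They give $B_k\Psi_{m/k}\le\Psi_{(m+1)/k}+o(1/k)$. The same induction proves (b).

**Step 3: conclusion.** Let $f\in C_c^\infty(X^\circ)$, $\kappa>0$ and $w=\frac12|\partial f|^2+\kappa$. Put $s=\operatorname{Re}\zeta$. The family $\phi_0+sf+s^2w$ is jointly psh for $\zeta$ in a small disc.

Apply $B_k^{\lfloor kt\rfloor}$ and take the upper semicontinuous regularization of the $\limsup$. By (ii) and (7.2) the result is jointly psh. By Step 2 it lies below the smooth family
$$\phi_t+e^t\big(sP_{0,t}f+s^2P_{0,t}w\big)$$
and agrees with it at $s=0$.

A smooth function touching a psh function from above has nonnegative complex Hessian at the contact point. Here this says that $|\partial P_{0,t}f|^2\le2e^{-t}P_{0,t}w$. Let $\kappa\to0$. ∎

## 8. Gromov–Hausdorff convergence

It suffices to treat a sequence as in (∗). Constants below are independent of $j$. Let $d_j$ and $d_\infty$ be the length distances at time $1$ on $Y_j^\circ$ and $X_\infty^\circ$.

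Choose a smooth convex nondecreasing function $\varsigma$ that vanishes on $(-\infty,-2]$ and has $\varsigma(0)=1$ and $\varsigma'\le1$. With $b$ as in (7.1), put $\zeta=\varsigma(\varepsilon b)$. Then
$$0\le1-\zeta^2\le2\varepsilon|b|,\qquad\Box(1-\zeta^2)\ge2|\partial\zeta|^2-C\varepsilon,\qquad\int|\partial\zeta|^2\omega_t^n\le C\varepsilon.\tag{8.1}$$
For fixed $\varepsilon$, Lemma 3.1 shows that the supports of $\zeta$ accumulate in a compact subset of $X_\infty^\circ$.

**Step 1: volumes of balls.** We give a short version of the auxiliary Monge–Ampère argument of [GPSS]. Let $0\le g\in C_c^\infty(Y_j^\circ)$ with $\|g\|_{L^{2n}(\mu_j)}\le1$, and solve $\mathrm{MA}(\psi)=c(1+g)^n\mu_j$. Then $v=\psi-u_1^j$ is uniformly bounded, and $\Delta v\ge c'g-n$ by the arithmetic–geometric mean inequality.

For compactly supported Lipschitz $f$, integration by parts gives
$$\int f^2e^v\Delta v\,\omega^n\le\int e^v|\partial f|^2\omega^n.$$
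Taking the supremum over $g$, we obtain
$$\|f^2\|_{L^\kappa}\le C\int(|\partial f|^2+f^2)\,\omega^n,\qquad\kappa=\frac{2n}{2n-1}.$$
By (8.1) this extends to all bounded Lipschitz $f$.

Apply it to $f=(R-d_j(x,\cdot))_+$ with $R\le1$. This gives $\operatorname{vol}B(x,R)\ge cR^2\operatorname{vol}B(x,R/2)^{1/\kappa}$. Iterating,
$$\operatorname{vol}B(x,R)\ge cR^{4n}.$$

The same proof applies to $\omega_\infty$ and to the flow on compact time intervals. Hence all the completions are compact and their diameters are uniformly bounded. This completes Theorem A(3).

The total volumes agree. So, given $R>0$, a large compact $K\subset X_\infty^\circ$ is $R$-dense in $X_\infty^\circ$, and its copy is $R$-dense in $Y_j^\circ$ for large $j$.

Local smooth convergence gives $\limsup d_j\le d_\infty$ and equicontinuity on $K\times K$. It remains to prove
$$\liminf d_j(x,x')\ge d_\infty(x,x')\qquad\text{for }x,x'\in X_\infty^\circ.\tag{8.2}$$

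**Step 2: the cutoff is negligible for the heat flow.** For small $\alpha'>0$ solve $\mathrm{MA}(\psi)=ce^{-\alpha'\beta_j}\mu_j$. By Lemma 3.1, $\psi$ is uniformly bounded. Moreover
$$\Box(u^j-\psi)\ge c'e^{-\alpha'\beta_j/n}-C\ge|b|-C'.$$
The maximum principle and (8.1) give
$$\int_0^1P_{s,1}(1-\zeta_s^2)\,ds\le C\varepsilon.$$

At any point, $a(s)=P_{s,1}(1-\zeta_s^2)$ is nonnegative, and $a'(s)\ge2P_{s,1}|\partial\zeta_s|^2-C\varepsilon$ by (8.1) and Duhamel's formula. Multiply by $1-s$ and integrate by parts. We obtain, everywhere on $Y_j^\circ$,
$$\int_0^1(1-s)P_{s,1}|\partial\zeta_s|^2\,ds\le C\varepsilon.\tag{8.3}$$

**Step 3: the lower bound for distances.** Let $f$ be smooth and bounded on $X_\infty^\circ$, with $|\nabla f|_{\omega_\infty}\le1$. Then $f_s=f\circ\lambda(s-1)$ has gradient at most $1$ for the limit metric at time $s$. Transplant $f_s$ to the support of $\zeta_s$ in $Y_j^\circ$. For small $\tau>0$ set
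$$F_j=\frac1\tau\int_{1-2\tau}^{1-\tau}P_{s,1}(\zeta_sf_s)\,ds.$$
Theorem B, Minkowski's inequality and (8.3) give, on all of $Y_j^\circ$,
$$|\nabla F_j|\le1+o_j(1)+C\|f\|_\infty\sqrt\varepsilon/\tau.$$

If $\chi$ is a fixed cutoff equal to $1$ near $x$, Duhamel's formula gives $P_{s,1}(1-\chi)(x)\le C_\chi(1-s)$ uniformly in $j$. Hence
$$F_j(x)=f(x)+O(\varepsilon)+o_\tau(1),$$
and likewise at $x'$.

Let $j\to\infty$, then $\varepsilon\to0$, then $\tau\to0$. We obtain $|f(x)-f(x')|\le\liminf d_j(x,x')$. The supremum of the left side over such $f$ is $d_\infty(x,x')$. This proves (8.2) and completes the proof of Theorem A. ∎
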